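\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Dsf}{\mathsf D}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ch}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Sing}{\operatorname{Sing}}

\title{Fractal singular sets in perimeter-penalised topology optimisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study the minimisation of the compliance of a two-phase conductor with a perimeter penalty, in dimension $d\ge3$. The regularity theory for this problem gives upper bounds on the size of the singular set of an optimal interface. We prove a lower bound. For every fixed weight of the perimeter and every $s<d-\frac32$, if the contrast between the two conductivities is large enough, then the singular set of \emph{every} optimal design has Hausdorff dimension at least $s$. In three dimensions the singular set is therefore larger than a curve, and the penalty does not impose a smallest length scale on the design.

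The singularities are created by topological perturbations along trees of thin fibres. We show that these are governed by a branched transport problem, and that a cube in which the two phases exchange flux contains many smaller cubes with the same property.
\end{abstract}

\section{Introduction}

\subsection{Scope of the paper}

In topology optimisation one distributes a material in a design region without prescribing the number of its components or holes. The topological derivative \cite{SZ} detects where a small inclusion should be inserted. Delfour \cite{De} and Baumann, Mazari-Fouquer and Sturm \cite{BMS} allow the inclusion to be the dilatation of a curve or of a surface. In \cite{BMS} such dilatations act on lower order terms, while the conductivity is perturbed only near a point. Here we ask what dilatations of curves imply for optimal designs when they act on the conductivity.

Design problems for the conductivity often have no solution, because minimising sequences oscillate. Since \cite{AB}, a standard remedy has been to add the perimeter of the design to the cost. A ball of radius $r$, inserted where the state is smooth, then gains $O(r^d)$ and costs a multiple of $r^{d-1}$. One may therefore expect the penalty to suppress all small features. We prove that this fails for the basic model problem, the minimisation of the thermal compliance. At large but finite contrast, optimal designs have structure at all scales, on a set of codimension less than two.

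\paragraph{Earlier work}
For the minimisation of the Dirichlet energy plus the perimeter, Lin \cite{Lin} and Lin and Kohn \cite{LK} proved that the interface is regular outside an $\Ch^{d-1}$-null set. De Philippis and Figalli \cite{DF} and Fusco and Julin \cite{FJ} showed that this set has dimension at most $d-1-\kappa$, where $\kappa>0$ depends on $d$ and on the contrast. At small contrast it has dimension at most $d-8$ \cite{EF}. Compliance minimisation is the dual problem. Its partial regularity is due to Arroyo-Rabasa \cite{AR}. For a model of charged drops with the same leading order terms, De Philippis, Hirsch and Vescovo \cite{DHV} proved the bound $d-1-\kappa$ and asked about the structure of the singularities. The candidates discussed in \cite{FJ,DHV} are Taylor cones \cite{SLB}, which are point singularities in $\R^3$. We know of no earlier result showing that the singular set can have dimension larger than $d-3$.

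Tree-shaped conductors are familiar in heat transfer \cite{Be}. Branched transport \cite{Xia1,BCM} has been obtained as a limit of other functionals in \cite{OS,CGOS}, and fractal dimensions in branched transport models are studied in \cite{PSX,DGR}. Our theorem concerns the original design problem at a fixed contrast, where every fibre has positive thickness. The limit model is used only for a bounded number of scales at a time.

The proof borrows several ideas. The lower bound by slicing follows \cite{Wh,CDMS}. The dyadic trees are those of \cite{Xia1}, and Section~\ref{Se:Conc} proves a weak form of the interior regularity of optimal networks \cite{Xia2,BCM}. Lemma~\ref{Le:Clear} is modelled on the decay lemma of \cite{DCL}. The final count is a removability argument in the manner of Carleson \cite{Ca} and Harvey and Polking \cite{HP}.

\paragraph{Structure of the paper}
\begin{enumerate}
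\item[(a)] Sections~\ref{Se:Def} and~\ref{Se:Tube} introduce the problem and compute the cost of a dilated segment.
\item[(b)] Section~\ref{Se:Main} states the main theorem and the two local results behind it.
\item[(c)] Section~\ref{Se:Con} constructs the competitors and derives two a priori estimates.
\item[(d)] Section~\ref{Se:Lim} identifies the high contrast limit, and Section~\ref{Se:End} proves the theorems. The appendix collects some facts on branched transport.
\end{enumerate}

\subsection{The design problem and its flux formulation}\label{Se:Def}

\paragraph{Analytic setting}
Let $d\ge3$, let $\Dsf\subset\R^d$ be a bounded Lipschitz domain, and let $f\in L^\infty(\Dsf)$, $\beta>1$ and $\gamma>0$. For a measurable set $\Om\subset\Dsf$ we put $\beta_\Om:=\beta\chi_\Om+\chi_{\Dsf\setminus\Om}$ and denote by $u_\Om\in H^1_0(\Dsf)$ the solution of $-\Div(\beta_\Om\nabla u_\Om)=f$. An \emph{optimal design} is a minimiser of
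\begin{equation}\label{eq:J}
\mathcal J(\Om):=\int_\Dsf fu_\Om\,dx+\gamma\Per(\Om),\qquad \Om\subset\Dsf,
\end{equation}
where $\Per$ is the perimeter in $\R^d$. Optimal designs exist by the direct method. We write $\partial\Om$ for the support of $|D\chi_\Om|$. The singular set $\Sing(\Om)$ consists of the points of $\partial\Om\cap\Dsf$ that have no neighbourhood in which $\Om$ is, up to a rotation and a null set, the subgraph of a $C^1$ function.

\paragraph{Local minimisers}
Set
\begin{equation}\label{eq:param}
\eps:=\beta^{-1/(d-1)},\qquad \lambda:=(\gamma\eps^{d-2})^{-1/2},\qquad a_\Om:=\eps^{d-1}\chi_\Om+\chi_{\Om^c}.
\end{equation}
The energy of a set $\Om$ and a vector field $j$ is the measure
\[
\nu_{\Om,j}:=\eps^{2-d}|D\chi_\Om|+a_\Om|j|^2\,dx .
\]
By the principle of complementary energy,
\begin{equation}\label{eq:dual}
\lambda^2\mathcal J(\Om)=\min\big\{\nu_{\Om,j}(\overline\Dsf):\ j\in L^2(\Dsf)^d,\ -\Div j=\lambda f\big\},
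\end{equation}
and the minimum is attained at $j=\lambda\beta_\Om\nabla u_\Om$. We write $Q_r(x):=x+(-r,r)^d$ and $Q_r:=Q_r(0)$.

\begin{definition}
Let $0<\eps<1$. A pair $(\Om,j)$ of finite energy in a cube $Q$, with $\Div j\in L^\infty(Q)$, is a \emph{local minimiser} in $Q$ if $\nu_{\Om,j}(Q)\le\nu_{\Om',j'}(Q)$ whenever $\Div j'=\Div j$ and $(\Om',j')$ agrees with $(\Om,j)$ outside a compact subset of $Q$. It is \emph{thin} in $Q$ if $|\Om\cap Q|\le|Q|/2$.
\end{definition}

An optimal design and its flux form a local minimiser in every cube contained in $\Dsf$. To a cube $Q_r(x)$ we attach its \emph{energy}, its \emph{source} and its \emph{leak}:
\begin{gather*}
e(x,r):=r^{1-d}\nu_{\Om,j}(Q_r(x)),\qquad F(x,r):=r^{3/2}\|\Div j\|_{L^\infty(Q_r(x))},\\
\Lambda(x,r):=r^{3/2-d}\sup\Big\{\Big|\int_\Om j\cdot\nabla\psi\,dx\Big|:\ \psi\in C_c^\infty(Q_r(x)),\ r^2|\nabla^2\psi|\le1\Big\}.
\end{gather*}
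The leak measures the flux that enters or leaves the good conductor inside the cube. The change of variables $\Om\mapsto(\Om-x)/r$, $j\mapsto r^{1/2}j(x+r\,\cdot)$ preserves local minimality, the parameter $\eps$ and these three numbers. We therefore state local results in $Q_1$, and write $e,F,\Lambda$ for the values at $(0,1)$.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$. In a thin cube the relative isoperimetric inequality gives
\begin{equation}\label{eq:vol}
|\Om\cap Q_r(x)|\le C\big(\eps^{d-2}e(x,r)\big)^{d/(d-1)}r^d .
\end{equation}
In particular, subcubes of a given relative size are thin as soon as $\eps^{d-2}e(x,r)$ is small.

\subsection{Dilatations of curves and branched transport}\label{Se:Tube}

Let $b$ be the volume of the unit ball of $\R^{d-1}$. A cylinder of radius $R$ that carries a uniform axial field of total flux $\theta$ has energy per unit length
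\begin{equation}\label{eq:tube}
(d-1)b\,\eps^{2-d}R^{d-2}+\frac{\eps^{d-1}\theta^2}{bR^{d-1}} .
\end{equation}
The minimum over $R$ is $c_*|\theta|^\alpha$, where $c_*=c_*(d)>0$ and
\begin{equation}\label{eq:alpha}
\alpha:=\frac{2d-4}{2d-3}\in\Big[\frac23,1\Big),\qquad (d-1)(1-\alpha)=1-\frac\alpha2,\qquad \frac1\alpha=1+\frac1{2d-4}.
\end{equation}
It is attained at the \emph{optimal radius}, for which $R^{d-2}$ is a fixed multiple of $\eps^{d-2}|\theta|^\alpha$. By the isoperimetric and Cauchy--Schwarz inequalities no other cross-section does better: for bounded $A\subset\R^{d-1}$ and $g\in L^2(A)$,
\begin{equation}\label{eq:sharp}
\eps^{2-d}\Per(A)+\eps^{d-1}\int_Ag^2\ \ge\ c_*\Big(\int_A|g|\Big)^\alpha .
\end{equation}
Thus a network of thin fibres costs $c_*\sum(\text{length})\times|\text{flux}|^\alpha$, which is the energy of branched transport.

This suggests the following picture. A branch of length $r$ carries a flux of order $r^{d-3/2}$. It cannot release this flux along its length, because a curve has zero capacity, so it has to split. Conservation of flux then produces about $\rho^{-(d-3/2)}$ branches of length $\rho r$, and the argument repeats. Theorem~\ref{Th:Rep} below is the rigorous form of this step.

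\section{Main results}\label{Se:Main}

\subsection{The singular set of optimal designs}

\begin{theorem}\label{Th:Main}
Let $Q\subset\Dsf$ be a cube on which $f$ is bounded below by a positive constant. There is $\gamma_0=\gamma_0(\Dsf,Q,f)>0$, and for every $s\in(0,d-\frac32)$ there is $\beta_0=\beta_0(\Dsf,Q,f,s)$, with the following property. If
\begin{equation}\label{eq:range}
\beta\ge\beta_0\qquad\text{and}\qquad \beta^{-1}(\log\beta)^7\le\gamma\le\gamma_0\,\beta^{\frac{d-2}{d-1}},
\end{equation}
then for every optimal design $\Om$ there is a compact set $\Sigma\subset\partial\Om\cap Q$ such that:
\begin{enumerate}
\item[(i)] $\Ch^s(\Sigma)>0$;
\item[(ii)] $\liminf_{r\to0}|\Om\cap Q_r(y)|/|Q_r|\le\frac14$ for every $y\in\Sigma$, so that $\Sigma\subset\Sing(\Om)$.
\end{enumerate}
In particular $\dim_{\Ch}(\Sing(\Om)\cap Q)\ge s$. Moreover, $\nabla u_\Om\notin L^{2(d-s)}(Q)$.
\end{theorem}

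The range \eqref{eq:range} contains any fixed $\gamma>0$ once $\beta$ is large. For instance, let $\Dsf$ be the unit ball of $\R^3$, $f=1$ and $\gamma=1$. For large $\beta$, every optimal design has a singular set of dimension at least $1.49$, and the gradient of its state is not in $L^{3.02}$.

\begin{remark}
The upper bound on $\gamma$ has the right order. Indeed, comparison with the empty design bounds the energy by $C\lambda^2$. If $\beta$ and $\gamma\beta^{-(d-2)/(d-1)}$ are large, Lemma~\ref{Le:Clear} then shows that $\Om$ is null in the central half of $Q$.

We do not know whether the exponent $d-\frac32$ is optimal. The proof uses $d\ge3$, and it does not apply to the minimisation of the Dirichlet energy considered in \cite{AB,Lin}.
\end{remark}

\subsection{Reproduction of leaking cubes and the high contrast limit}

Given $\eta>0$, we call a cube \emph{good} if the pair is thin in it and its energy, source and leak satisfy
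\[
e\le1/\eta,\qquad F\le\eta,\qquad \Lambda\ge\eta .
\]

\begin{theorem}\label{Th:Rep}
There is $\eta=\eta(d)\in(0,1)$ with the following property. For all $s\in(0,d-\frac32)$ and $M\ge1$ there are $\rho_0,\eps_1>0$ such that, if $\eps\le\eps_1$ and $(\Om,j)$ is a thin local minimiser in $Q_1$ with $e\le M$, $F\le M$ and $\Lambda\ge1/M$, then for some $\rho\in[\rho_0,\frac12]$ there are at least $\rho^{-s}$ good cubes $Q_\rho(x_i)$ whose doubles $Q_{2\rho}(x_i)$ are disjoint and contained in $Q_1$.
\end{theorem}

Good cubes satisfy the hypothesis with $M=1/\eta$. Since rescaling does not change $\eps$, the theorem can be iterated indefinitely at a fixed contrast.

Its proof rests on a description of cubes whose leak is negligible: apart from a harmonic field, their energy lies close to a one-dimensional set. We write
\[
\Theta(K):=K^\alpha\log^2(2+K),\qquad \mathcal X_\delta:=\tfrac\delta4\mathbf Z^d\cap\overline{Q}_{1/4}.
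\]

\begin{proposition}\label{Pr:Lim}
Let $(\Om_k,j_k)$ be thin local minimisers in $Q_1$ with parameters $\eps_k\to0$ and energies $e_k>0$ such that $\eps_k^{d-2}e_k\to0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $e_k\to0$ and $F_k=o(\sqrt{e_k})$;
\item[(b)] $e_k\to e_\infty\in(0,\infty)$, $F_k\to0$ and $\Lambda_k\to0$;
\item[(c)] $e_k\to\infty$ and $\Theta(F_k)=o(e_k)$.
\end{enumerate}
Then, along a subsequence, $e_k^{-1}\nu_{\Om_k,j_k}\rightharpoonup|Y|^2dx+m$ in $Q_1$, where $Y$ is the gradient of a harmonic function and $m$ is a nonnegative measure. In case (a) we have $m=0$, and in case (c) we have $Y=0$. There is a constant $C'$, depending on the sequence, such that for every $\delta\in(0,\frac18]$,
\begin{equation}\label{eq:conc}
m(\overline Q_\delta(x))\le C'\delta^{d+6}\quad\text{for all but at most $C'\delta^{-9/8}$ points }x\in\mathcal X_\delta .
\end{equation}
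\end{proposition}

\section{Preliminary results on trees and local minimisers}\label{Se:Con}

\subsection{Dilatations of trees}

The \emph{cost} of a set $A$ and a field $J$ that vanishes outside $A$ is
\[
\Cc(A,J):=\eps^{2-d}\Per(A)+\eps^{d-1}\int|J|^2dx .
\]

\paragraph{Wirings}
Consider a graph with straight edges, each with a length $\ell$, a flux $\theta$ and a radius $R\le\ell$. Around each edge we place the cylinder of radius $R$ with the uniform field of flux $\theta$. Its cost $w$ is $\ell$ times \eqref{eq:tube}. At each vertex $v$ we place the ball $B_v$ whose radius is the largest radius of an incident edge. \emph{In all divergence identities for wirings, $\delta_v$ stands for the uniform probability measure on $B_v$.}

The divergence of the field of a cylinder is carried by its two end discs. If $\Delta\subset B_v$ is such a disc, the trace and Sobolev inequalities give
\[
|\operatorname{mean}_\Delta\varphi-\operatorname{mean}_{B_v}\varphi|\le CR^{1-d/2}\|\nabla\varphi\|_{L^2(B_v)},
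\]
whatever the radius of $B_v$. By duality, a field in $B_v$ of squared norm at most $C\theta^2R^{2-d}$ moves the divergence from $\Delta$ to $\delta_v$. We charge this field to the edge, and we charge the perimeter of $B_v$ to the edge that determines its radius. These \emph{end terms} amount to at most $CwR/\ell$.

The union $A$ of the cylinders and balls, together with the sum $J$ of all these fields, is called a \emph{wiring}. An edge from $x$ to $y$ contributes $\theta(\delta_x-\delta_y)$ to $\Div J$. If the pieces have bounded overlap, then $\Cc(A,J)\le C\sum w$.

Consider now a fixed finite graph whose edges meet only at vertices, with optimal radii. Two cylinders can overlap only within a distance $O(\max R_i)$ of a vertex. Hence
\begin{equation}\label{eq:network}
\Cc(A,J)\le(c_*+o(1))\sum_i\ell_i|\theta_i|^\alpha\qquad\text{as }\eps^{d-2}\max_i|\theta_i|^\alpha\to0 .
\end{equation}

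\paragraph{The tree over a square}
A \emph{square} is a $(d-1)$-dimensional cube. Let $S$ be a square of side $h$ with unit normal $n$. For a dyadic subsquare $\sigma$ of side $\ell_\sigma$, let $x_\sigma$ be the point at height $\ell_\sigma$ above its centre. We join $x_\sigma$ to the corresponding point of the parent square. The root of this tree is $x_S$.

Suppose that the edge of $\sigma$ has radius at most $\ell_\sigma/10$. Then its pieces lie above the parent of $\sigma$, at heights comparable to $\ell_\sigma$. The wiring therefore has bounded overlap and lies in the box $S\times(0,2h)$. We denote by $\mathfrak b_S$ the uniform probability measure on this box.

The first construction gathers the flux that crosses a set of small perimeter.

\begin{lemma}[Collector]\label{Le:Coll}
Let $E\subset S$ satisfy $|E|\le|S|/2$ and $\Per(E;S)<c_1h^{d-2}$, where $c_1=c_1(d)$ is small, and let $g\in L^2(E)$. There is a pair $(A,J)$ in $S\times[0,2h]$ such that
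\[
\Div J=g\,\Ch^{d-1}\lfloor E-\Big(\int_Eg\Big)\delta_{x_S},\qquad
\Cc(A,J)\le Ch\Big(\eps^{2-d}\Per(E;S)+\eps^{d-1}\int_Eg^2\Big).
\]
\end{lemma}

\begin{proof}
Extend $g$ by zero, and let $p_\sigma$ be the perimeter of $E$ in the open square $\sigma$. Subdivide $S$ dyadically, and stop at $\sigma$ as soon as $p_\sigma\ge c_1\ell_\sigma^{d-2}$.

Suppose that $\sigma$ is not stopped and that $E$ fills at most half of it. The relative isoperimetric inequality gives $|E\cap\sigma|\le Cp_\sigma^{(d-1)/(d-2)}\le2^{-d}|\sigma|$, so $E$ fills at most half of each child. By induction this holds in all the squares that we meet. By Lebesgue's density theorem, the stopped squares cover almost all of $E$.

For each square $\sigma\ne S$ that we meet, give its edge the flux $q_\sigma:=\int_\sigma g$, directed towards the root, and the radius defined by $R_\sigma^{d-2}=\min\{p_\sigma,c_1\ell_\sigma^{d-2}\}$. Edges of radius zero carry no flux and are omitted. We have $|E\cap\sigma|\le CR_\sigma^{d-1}$, hence $q_\sigma^2\le CR_\sigma^{d-1}\int_\sigma g^2$. So the edge costs at most
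\begin{equation}\label{eq:edge}
C\ell_\sigma\Big(\eps^{2-d}p_\sigma+\eps^{d-1}\int_\sigma g^2\Big).
\end{equation}
For a stopped square we add the box $\sigma\times(0,2\ell_\sigma)$ to $A$. Since $R_\sigma$ is comparable to $\ell_\sigma$, the trace inequality provides a field in this box with divergence $g\,\Ch^{d-1}\lfloor\sigma-q_\sigma\delta_{x_\sigma}$ and squared norm at most $C\ell_\sigma\int_\sigma g^2$. These boxes are disjoint, and their costs also obey \eqref{eq:edge}.

Summing \eqref{eq:edge} within each generation, and then over the generations, gives the bound on the cost and the convergence of the fields in $L^2$. The divergence identity passes to the limit, because the sum of $|q_\sigma|$ over the unstopped squares of generation $N$ tends to zero as $N\to\infty$.
\end{proof}

The second construction releases a concentrated flux into the poor conductor.

\begin{lemma}[Diffuser]\label{Le:Diff}
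Let $q\in\R$ satisfy $\eps^{d-2}|q|^\alpha\le ch^{d-2}$. There are a wiring $(A,J)$ and a field $G$, both in $S\times(0,2h)$, such that
\[
\Div(J+G)=q(\delta_{x_S}-\mathfrak b_S),\qquad \Cc(A,J)\le Ch|q|^\alpha,\qquad \|G\|_{L^2}^2\le Cq^2h^{2-d}.
\]
\end{lemma}

\begin{proof}
Take $N$ generations of the tree. Give the edges of generation $i$ the flux $q_i=2^{-i(d-1)}q$, directed away from the root, and the optimal radius $R_i$. Since $(d-1)\alpha\ge d-2$, the hypothesis gives $R_i\le2^{-i}h/10$. By \eqref{eq:alpha}, generation $i$ costs at most $Ch|q|^\alpha2^{-i\alpha/2}$, which is summable.

It remains to find $G$ with $\Div G=q_N\sum_\sigma\delta_{x_\sigma}-q\mathfrak b_S$, the sum being over generation $N$. Test this measure with a function $\varphi$. Compare the mean of $\varphi$ on the ball at $x_\sigma$ with its mean on $\sigma$, and its mean on $S$ with its mean on the box. As the boxes $\sigma\times(0,2\ell_\sigma)$ are disjoint, the pairing is at most
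\[
C\Big(\big(2^{N(d-1)}q_N^2R_N^{2-d}\big)^{1/2}+|q|h^{1-d/2}\Big)\|\nabla\varphi\|_{L^2(S\times(0,2h))}.
\]
Now $2^{N(d-1)}q_N^2R_N^{2-d}=C\eps^{2-d}|q|^{2-\alpha}2^{-N(d-1)(1-\alpha)}$ tends to zero as $N\to\infty$. We choose $N$ large and conclude by duality.
\end{proof}

The third construction absorbs a bounded source.

\begin{lemma}[Irrigation]\label{Le:Irr}
Let $Q$ be a cube with centre $x_0$, and let $\|g\|_{L^\infty(Q)}\le K$ with $\eps^{d-2}K^\alpha\le c$. There are a wiring $(A,J)$ and a field $G$, both in $Q$, such that
\[
\Div(J+G)=g\chi_Q-\Big(\int_Qg\Big)\delta_{x_0},\qquad \Cc(A,J)\le C\Theta(K),\qquad \|G\|_{L^2}^2\le C\min\{K^2,K^{2/3}\}.
\]
Here $c$ and $C$ also depend on the side of $Q$.
\end{lemma}

\begin{proof}
Subdivide $Q$ dyadically, down to cells of side $2h$ comparable to $\min\{1,K^{-2/3}\}$. Join the centre of each dyadic cube $P$ to that of its parent, with flux $\int_Pg$ and optimal radius. If $P$ has side $\ell$, the hypothesis makes this radius a small multiple of $\ell$. The cubes of side $\ell$ together cost at most
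\[
C\ell^{1-d}(K\ell^d)^\alpha=CK^\alpha\ell^{(d-3)/(2d-3)}\le CK^\alpha .
\]
In each cell $P$ place a diffuser with $q=-\int_Pg$, over the square $S$ of side $h$ centred in one face of $P$. Its root is the centre of $P$. The diffusers together cost at most $CK^\alpha$. There are at most $C\log(2+K)$ generations, so the triangle inequality in $L^2$ gives the bound on $\Cc(A,J)$.

By Poincar\'e's inequality, $g\chi_P-(\int_Pg)\mathfrak b_S$ is the divergence of a field in $P$ with squared norm at most $CK^2h^{d+2}$. The field $G$ of the diffuser obeys the same bound. Summing over the cells gives $\|G\|_{L^2}^2\le CK^2h^2$.
\end{proof}

\subsection{A priori estimates}

The Cauchy--Schwarz inequality bounds averages of the flux in the poor conductor by $\sqrt e$. Comparison with the insertion of a tree improves the exponent.

\begin{lemma}\label{Le:Nuc}
For each $M\ge1$ there is $\eps_0(M)>0$ such that, if $\eps\le\eps_0(M)$ and $(\Om,j)$ is a local minimiser in $Q_1$ with $e\le M$, then
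\[
\Big|\int_{\Om^c}j\cdot\varphi\,dx\Big|\le C(1+e)^{3/10}\|\nabla\varphi\|_{L^\infty}\qquad\text{for all }\varphi\in C^1_c(Q_{1/2})^d .
\]
\end{lemma}

\begin{proof}
Let $\|\nabla\varphi\|_{L^\infty}=1$ and $t=(1+e)^{3/10}$. Apply Lemma~\ref{Le:Irr} in $Q_{1/2}$ with $g=-t\Div\varphi$. Then $V:=J+G+t\varphi$ is divergence free, $\Cc(A,J)\le Ct^2$ and $\|G\|_{L^2}\le Ct^{1/3}$. Below, $o(1)$ refers to $\eps\to0$, uniformly for $e\le M$. The isoperimetric inequality gives $|A|=o(1)$.

Let $h=\frac14(1+e)^{-1/2}$, and denote translation by $y$ with a subscript. By Fubini's theorem there is $y\in Q_h$ such that
\[
\int_{A_y}a_\Om|j|^2\le e\,|A|\,h^{-d}=o(1).
\]
Compare $(\Om,j)$ with the two pairs $(\Om\cup A_y,\,j\pm V_y)$. Since $a':=a_{\Om\cup A_y}\le a_\Om$, we obtain
\[
2\Big|\int a'j\cdot V_y\Big|\le\eps^{2-d}\Per(A)+\int a'|V_y|^2\le Ct^2 .
\]
On the other hand,
\[
\int a'j\cdot V_y=\int_{\Om^c}j\cdot(G+t\varphi)_y+\eps^{d-1}\int_{\Om\cup A_y}j\cdot V_y-\int_{A_y\setminus\Om}j\cdot(G+t\varphi)_y .
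\]
By Cauchy--Schwarz, the last two terms are at most $Ct\big((\int_{A_y}a_\Om|j|^2)^{1/2}+(\eps^{d-1}e)^{1/2}\big)=o(1)$. Since $\|\varphi_y-\varphi\|_{L^2}\le Ch$, we conclude that
\[
\Big|\int_{\Om^c}j\cdot\varphi\Big|\le Ct+Ct^{-2/3}\sqrt e+Ch\sqrt e+o(1)\le Ct . \qedhere
\]
\end{proof}

\paragraph{Slices}
For a relatively open subset $S$ of a hyperplane, the \emph{slice energy} is
\[
\mathcal E(S):=\eps^{2-d}\Per(\Om\cap S;S)+\int_Sa_\Om|j|^2d\Ch^{d-1}.
\]
For the boundary of a cube we add the contributions of the faces. By the slicing theory of sets of finite perimeter, the integral of $\mathcal E$ over parallel hyperplanes, or over the boundaries of concentric cubes, is at most the energy of the region that they sweep. If $\Om$ fills at most half of a square $S$, the relative isoperimetric and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:slice}
\Ch^{d-1}(\Om\cap S)\le C\big(\eps^{d-2}\mathcal E(S)\big)^{\frac{d-1}{d-2}},\qquad
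\Big(\int_{\Om\cap S}|j|\Big)^\alpha\le C\mathcal E(S).
\end{equation}
The same holds for any bounded convex $S$, with $C$ depending on $S$.

\begin{lemma}\label{Le:Mass}
Let $0<t_0<1$ and let $(\Om,j)$ be a thin local minimiser in $Q_1$ with $F\le I:=1+e^{1/\alpha}$. If $\eps$ and $\eps^{d-2}e$ are small, depending on $t_0$, then
\[
\int_{\Om\cap Q_{t_0}}|j|\,dx\le C(t_0)\,(e+e^{1/\alpha}).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $t_0$. Let $\varrho(x)$ be the distance from $x$ to the essential support of $\chi_{\Om^c}$. By \eqref{eq:vol}, $\varrho$ is uniformly small on $Q_{t_0}$.

\underline{A pointwise bound.}
Varying $j$ alone shows that $a_\Om j=\eps^{d-1}\nabla w$ for some $w\in H^1(Q_1)$. Thus $j\cdot\nabla w\ge0$ in $Q_1$, and $j=\nabla w$ in $\Om$. By \eqref{eq:vol} and \eqref{eq:slice}, there is $t\in(\frac{1+t_0}2,1)$ with $\int_{\partial Q_t}|j|\le CI$. Multiplying $\Div j$ by a truncation of $w$ and integrating over $Q_t$, we get
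\begin{equation}\label{eq:level}
\int_{\Om\cap Q_t\cap\{w_1\le w\le w_2\}}|\nabla w|^2\le CI(w_2-w_1)\qquad\text{for all }w_1<w_2 .
\end{equation}
Let $x\in Q_{t_0}$ with $r:=\varrho(x)/2>0$. In $B_{2r}(x)$ we have $|\Delta w|\le I$. Let $y$ maximise $(r-|y-x|)^{d-1}|\nabla w(y)|$ over $\overline B_r(x)$, and put $\ell=(r-|y-x|)/2$ and $L=|\nabla w(y)|$. Then $|\nabla w|\le2^{d-1}L$ in $B_\ell(y)$. The interior gradient estimate and \eqref{eq:level} give
\[
L^2\le C\ell^{-d}\int_{B_\ell(y)}|\nabla w|^2+CI^2\ell^2\le CIL\ell^{1-d}+CI^2\ell^2 .
\]
Hence $L\ell^{d-1}\le CI$, and therefore $|j(x)|\le CI\varrho(x)^{1-d}$.

\underline{The volume near the interface.}
Adding a ball to $\Om$ does not increase $a_\Om$. So minimality gives $\Per(\Om;B_r(z))\le\frac{d}{dr}|B_r(z)\setminus\Om|$ for a.e.\ $r$. The isoperimetric inequality then yields $|B_r(z)\setminus\Om|\ge cr^d$ whenever $\varrho(z)=0$. Consequently, if $x\in\Om$ and $\varrho(x)\le r$, the mean of $|\chi_\Om(x+y)-\chi_\Om(x)|$ over $|y|<2r$ is at least $c$. Integrating in $x$, we get for small $r$
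\[
|\{x\in\Om\cap Q_{t_0}:\varrho(x)\le r\}|\le Cr\Per(\Om;Q_1)\le Cr\eps^{d-2}e .
\]

\underline{Conclusion.}
Use Cauchy--Schwarz on $\{\varrho\le r\}$, and the pointwise bound on each of the sets $\{2^ir<\varrho\le2^{i+1}r\}$. This gives
\[
\int_{\Om\cap Q_{t_0}}|j|\le Ce\,(r/\eps)^{1/2}+CIe\,(\eps/r)^{d-2}.
\]
The choice $r=\eps\max\{1,e\}^{1/(d-2)}$ and \eqref{eq:alpha} finish the proof.
\end{proof}

\section{Proof of Proposition \ref{Pr:Lim}}\label{Se:Lim}

\subsection{Preliminary results on branched transport}

We identify normal $1$-currents with compactly supported vector measures $T$ whose divergence is a measure. We use two theorems about them.

\begin{itemize}
\item \emph{Rectifiable slices} \cite{Wh}. If almost all slices of $T$ by hyperplanes orthogonal to the coordinate axes are purely atomic, then $T=\theta\tau\,\Ch^1\lfloor\Gamma$, where $\Gamma$ is countably $1$-rectifiable, $\tau$ is a unit tangent to $\Gamma$ and $\theta>0$.
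\item \emph{Decomposition into arcs} \cite{Sm,PS}. There is a finite measure $\pi$ on simple rectifiable arcs $L$ such that $\int\Ch^1\lfloor L\,d\pi(L)\le|T|$, and such that the images of $\pi$ under the initial and final point maps are $(\Div T)^+$ and $(\Div T)^-$.
\end{itemize}

A signed measure is \emph{balanced} if its integral is zero, and $\|\mu\|$ denotes its total variation. For a finitely supported balanced measure $\mu$, let $W(\mu)$ be the infimum of $\sum\ell_i|\theta_i|^\alpha$ over all finite graphs with straight edges whose fluxes $\theta_i$ have divergence $\mu$. Clearly $W$ is subadditive. The following facts are standard \cite{Xia1,BCM}; proofs are given in the appendix.

\begin{lemma}\label{Le:W}
\begin{enumerate}
\item[(i)] The function $W$ extends to all balanced measures on $\partial Q_t(x)$. The extension is subadditive and continuous along weakly-$*$ convergent sequences, and $W(\mu)\le Ct\|\mu\|^\alpha$.
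\item[(ii)] If $L_1,\dots,L_N$ are simple rectifiable arcs, $L_i$ joins $x_i$ to $y_i$, and $q_i>0$, then
\[
W\Big(\sum_iq_i(\delta_{x_i}-\delta_{y_i})\Big)\le\int\Big(\sum_iq_i\chi_{L_i}\Big)^\alpha d\Ch^1 .
\]
\end{enumerate}
\end{lemma}

\subsection{Compactness and the lower bound}\label{Se:LB}

By \eqref{eq:vol} we may assume that $\sum_k|\Om_k\cap Q_1|<\infty$. Then the area of almost every slice of $\Om_k$ tends to zero. Passing to a further subsequence,
\begin{gather*}
e_k^{-1}\nu_{\Om_k,j_k}\rightharpoonup\nu_\infty,\qquad
e_k^{-1}\big(\eps_k^{2-d}|D\chi_{\Om_k}|+\eps_k^{d-1}\chi_{\Om_k}|j_k|^2dx\big)\rightharpoonup m,\\
e_k^{-1/2}\chi_{\Om_k^c}j_k\rightharpoonup Y\quad\text{in }L^2(Q_1)^d .
\end{gather*}
By lower semicontinuity, $\nu_\infty\ge m+|Y|^2dx$. The field $Y$ is curl free, because it is also the weak limit of the gradients $e_k^{-1/2}a_{\Om_k}j_k$. It is divergence free in case (a), by Lemma~\ref{Le:Mass}, and in case (b), because $\Lambda_k\to0$.

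For the rest of this subsection we are in case (b) or (c). By Lemma~\ref{Le:Mass} we may assume that $e_k^{-1/\alpha}\chi_{\Om_k}j_k\rightharpoonup T$ as measures locally in $Q_1$, and that the total variation measures also converge. We have $\Lambda_k+F_k=o(e_k^{1/\alpha})$; in case (c) this follows from $\Lambda_k\le C(\sqrt{e_k}+F_k)$. Hence $\Div T=0$. Moreover $e_k^{-1/\alpha}j_k\rightharpoonup T+Y'$, where $Y'=e_\infty^{1/2-1/\alpha}Y$ in case (b) and $Y'=0$ in case (c). We claim that
\begin{equation}\label{eq:LB}
T=\theta\tau\,\Ch^1\lfloor\Gamma\ \text{ is rectifiable,}\qquad m\ge c_*\theta^\alpha\Ch^1\lfloor\Gamma .
\end{equation}

Fix a unit vector $\xi$, and let $H_t=Q_1\cap\{x\cdot\xi=t\}$. For $\varphi\in C_c^1(Q_1)$ we have $\int_{H_t}\varphi\,j_k\cdot\xi=\int_{\{x\cdot\xi<t\}}\Div(\varphi j_k)$. Therefore, for a.e.\ $t$,
\begin{equation}\label{eq:sliceconv}
e_k^{-1/\alpha}j_k\cdot\xi\to T_t+Y'\cdot\xi\quad\text{in the sense of distributions on }H_t,
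\end{equation}
where $T_t$ is the slice of $T$.

Fix such a $t$ and a subsequence along which $\mathcal E_k(H_t)/e_k$ is bounded. By \eqref{eq:slice}, after a further extraction, the measures $e_k^{-1/\alpha}\chi_{\Om_k}|j_k|\Ch^{d-1}\lfloor H_t$ converge to a measure $\mu_1$. The slice energy measures, without the part in $\Om_k^c$ and divided by $e_k$, converge to a finite measure $\mu_2$.

Let $K\subset H_t$ be compact and let $\delta>0$ be small. Cut $\Om_k\cap H_t$ along a level set of $\operatorname{dist}(\cdot,K)$, at a suitable level in $(\delta,2\delta)$. By the coarea formula and \eqref{eq:slice}, this adds a perimeter of at most $\Ch^{d-1}(\Om_k\cap H_t)/\delta=o(\eps_k^{d-2}e_k)$. Applying \eqref{eq:sharp}, and letting $k\to\infty$ and then $\delta\to0$, we get
\[
c_*\mu_1(K)^\alpha\le\mu_2(K).
\]
This extends to Borel sets. Splitting the non-atomic part of $\mu_1$ into many pieces of equal mass shows that it vanishes, since $\alpha<1$. Hence the part of the left-hand side of \eqref{eq:sliceconv} in $\Om_k$ subconverges to an atomic measure $\sum\theta_i\delta_{z_i}$ with $c_*|\theta_i|^\alpha\le\mu_2(\{z_i\})$. The part in $\Om_k^c$ subconverges weakly in $L^2(H_t)$. These two limits are the atomic and the absolutely continuous part of the right-hand side of \eqref{eq:sliceconv}, so they do not depend on the subsequence.

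The set of $t$ for which $\mathcal E_k(H_t)>Ne_k$ has measure at most $1/N$. It follows that the functions
\[
t\mapsto e_k^{-1/\alpha}\int_{H_t\setminus\Om_k}\varphi\,j_k\cdot\xi
\]
converge in measure to the absolutely continuous part tested with $\varphi$. They also converge weakly in $L^2$ to $\int_{H_t}\varphi\,Y'\cdot\xi$. So the absolutely continuous part is $Y'\cdot\xi$, and $T_t$ is the atomic part. By the rectifiable slices theorem, applied on subcubes, $T$ is rectifiable.

Finally, let $U\Subset Q_1$ be open and $\delta>0$. For each $t$ choose a subsequence that realises the lower limit of the sum of $\delta\mathcal E_k(H_t)/e_k$ and the mass on $U$ of the measures defining $\mu_2$. Fatou's lemma and the coarea formula give
\[
c_*\int_{\Gamma\cap U}\theta^\alpha|\tau\cdot\xi|\,d\Ch^1\le m(\overline U)+\delta .
\]
Thus $m\ge c_*\theta^\alpha|\tau\cdot\xi|\Ch^1\lfloor\Gamma$. Letting $\xi$ range over a countable dense set proves \eqref{eq:LB}.

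\subsection{The upper bound}\label{Se:UB}

Put $\widetilde Y=Y$ in cases (a) and (b), and $\widetilde Y=0$ in case (c). In case (a) put $T=0$. Fix $x_0\in Q_1$. For a.e.\ $t$ such that $Q:=Q_t(x_0)\Subset Q_1$, slicing gives
\[
\mu_t:=\Div(T\lfloor Q)=\sum_{z\in\Gamma\cap\partial Q}\pm\theta(z)\delta_z .
\]
We claim that, for a.e.\ such $t$,
\begin{equation}\label{eq:UB}
\nu_\infty(Q)\le\int_Q|\widetilde Y|^2dx+c_*W(\mu_t).
\end{equation}

For a.e.\ $t$ there is a subsequence along which $\mathcal E_k(\partial Q)\le Ce_k$. We work along it and drop the index $k$. In this subsection $C$ may depend on $t$ and on the sequence, but not on $k$ or on the parameter $h$ below. Let $n$ be the inner normal of $Q$ and $g=j\cdot n$, so that
\begin{equation}\label{eq:target}
\Div(j\chi_Q)=g\,\Ch^{d-1}\lfloor\partial Q+\chi_Q\Div j .
\end{equation}
We build a competitor in $\overline Q$ with the same divergence. Put
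\[
g_0:=g\chi_{\Om^c}-\sqrt e\,\widetilde Y\cdot n,\qquad\text{so that }\|g_0\|_{L^2(\partial Q)}\le C\sqrt e .
\]
Divide $\partial Q$ into squares $S$ of small side $h$. For large $k$, Lemma~\ref{Le:Coll} applies in each of them with $E=\Om\cap S$. The collectors bring the fluxes $q_S:=\int_{\Om\cap S}g$ to the points $x_S$, at a total cost of at most $Che$.

\underline{Case (a).}
At $x_S$ attach a diffuser of flux $q_S$. By \eqref{eq:slice}, $\sum|q_S|^\alpha\le Ce$. So the diffusers cost at most $Che$. Also $\sum|q_S|=o(\sqrt e)$, so their fields $G$ have norm $o(\sqrt e)$. We add the field $\sqrt e\,Y\chi_Q+Z$, where $Z$ vanishes outside $Q$ and has the least $L^2$ norm subject to
\[
\Div Z=g_0\,\Ch^{d-1}\lfloor\partial Q+\sum_Sq_S\mathfrak b_S+\chi_Q\Div j .
\]
The right-hand side is balanced, and the total divergence is now \eqref{eq:target}. By Lemma~\ref{Le:Mass} and \eqref{eq:target}, $g/\sqrt e\to Y\cdot n$ as distributions. By \eqref{eq:slice}, $g\chi_\Om/\sqrt e\to0$ in $L^1(\partial Q)$. Hence $g_0/\sqrt e\rightharpoonup0$ in $L^2(\partial Q)$. The trace operator $H^1(Q)\to L^2(\partial Q)$ is compact, so $\|Z\|_{L^2}=o(\sqrt e)$.

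\underline{Cases (b) and (c).}
At $x_S$ attach a diffuser of flux $d_S:=-\int_Sg_0$. By H\"older's inequality and \eqref{eq:alpha}, the diffusers cost at most
\[
Ch\sum_S|d_S|^\alpha\le Ch^{\alpha/2}e^{\alpha/2}\le Ch^{\alpha/2}e .
\]
Their fields $G$ have total squared norm at most $Ch^{2-d}\sum d_S^2\le Che$. By the trace inequality on each box, there is a field $Z$ in $Q$ with
\[
\Div Z=g_0\,\Ch^{d-1}\lfloor\partial Q+\sum_Sd_S\mathfrak b_S,\qquad \|Z\|_{L^2}^2\le Che .
\]
We add $\sqrt e\,\widetilde Y\chi_Q+Z$. We also add the construction of Lemma~\ref{Le:Irr} for the source $\Div j$. Its cost, and the squared norm of its field $G$, are at most $C\Theta(F)=o(e)$.

To reach \eqref{eq:target}, it remains to add a wiring with the balanced divergence
\[
\sum_Ss_S\delta_{x_S}+s_0\delta_{x_0},\qquad s_S:=q_S-d_S=\int_S(g-\sqrt e\,\widetilde Y\cdot n),\qquad s_0:=\int_Q\Div j .
\]
Here $s_0=o(e^{1/\alpha})$. The functions $e^{-1/\alpha}(g-\sqrt e\,\widetilde Y\cdot n)$ are bounded in $L^1(\partial Q)$ by \eqref{eq:slice}, and they converge to $\mu_t$ by \eqref{eq:target}. Extract limits $\bar s_S$ of $e^{-1/\alpha}s_S$, and let $\mu^h$ have the mass $\bar s_S$ at the centre of each $S$. Then $\mu^h$ is balanced and $\mu^h\rightharpoonup\mu_t$ as $h\to0$.

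Take a nearly optimal graph for $W(\mu^h)$. Join the centre of each $S$ to $x_S$, which costs $h\sum|\bar s_S|^\alpha\le Ch^{\alpha/2}$. Then project the graph on the convex hull of the points $x_S$, which does not increase its cost. Multiply its fluxes by $e^{1/\alpha}$, and carry the discrepancies $s_S-e^{1/\alpha}\bar s_S=o(e^{1/\alpha})$ along the segments $[x_S,x_0]$. After subdividing the edges, \eqref{eq:network} gives the required wiring, compactly contained in $Q$, at a cost of at most
\[
\big(c_*W(\mu^h)+Ch^{\alpha/2}+o(1)\big)e .
\]

\underline{Comparison.}
In all cases, let $A\subset\overline Q$ be the union of the sets constructed. We use the design $(\Om\setminus Q)\cup A$, with the field equal to $j$ outside $Q$ and to the sum of all the constructed fields in $Q$. Cutting $\Om$ along $\partial Q$ adds the perimeter $\Ch^{d-1}(\Om\cap\partial Q)$, which is $o(\eps^{d-2}e)$ by \eqref{eq:slice}. The fields of type $J$ vanish outside $A$. The other fields have squared norm $O(e)$, so on $A$, where the weight is $\eps^{d-1}$, they contribute $o(e)$. Minimality and the triangle inequality in $L^2$ give
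\[
\nu_\infty(Q)\le\int_Q|\widetilde Y|^2dx+c_*W(\mu^h)+Ch^{\alpha/4},
\]
with $\mu^h=0$ in case (a). Letting $h\to0$ and using Lemma~\ref{Le:W}(i) proves \eqref{eq:UB}.

In case (a) this gives $\nu_\infty=|Y|^2dx$ and $m=0$, and the proposition is proved.

\subsection{Concentration of the limit measure}\label{Se:Conc}

We are left with cases (b) and (c).

\paragraph{Replacing the current by finitely many arcs}
Let $Q=Q_t(x_0)$ satisfy \eqref{eq:UB}. Let $X$ be a set of $N$ atoms of $\mu_t$, and put $\varsigma:=|\mu_t|(\partial Q\setminus X)$. We show that there is a Borel set $\Gamma'$ such that
\begin{equation}\label{eq:round}
\Ch^1(\Gamma')\le CN,\qquad
W(\mu_t)\le\int_{\Gamma\cap Q}\theta^\alpha d\Ch^1-c\int_{(\Gamma\cap Q)\setminus\Gamma'}\theta^\alpha d\Ch^1+C\varsigma^\alpha .
\end{equation}

Let $\pi$ be a decomposition of $T\lfloor Q$ into arcs. For $x,y\in X$, let $\pi_{xy}$ be the mass of the arcs from $x$ to $y$, and put $\mu':=\sum\pi_{xy}(\delta_x-\delta_y)$. Then $\|\mu_t-\mu'\|\le2\varsigma$, so $W(\mu_t)\le W(\mu')+C\varsigma^\alpha$.

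The rows of $(\pi_{xy})$ are indexed by the positive atoms in $X$ and its columns by the negative ones. The nonnegative matrices with the same row and column sums form a polytope defined by $N$ linear equations. Its vertices have at most $N$ nonzero entries. Choose a vertex at random, with expectation $(\pi_{xy})$. For each of its nonzero entries $q_i$, in position $(x,y)$, choose an arc $L_i$ according to $\pi$ conditioned on going from $x$ to $y$. These weighted arcs have divergence $\mu'$. Put $\vartheta:=\sum q_i\chi_{L_i}$. The expectation of the measure $\vartheta\Ch^1$ is at most $|T|\lfloor Q$. Hence $\vartheta\Ch^1$ is almost surely carried by $\Gamma\cap Q$, and $\mathbb E\vartheta\le\theta$ holds $\Ch^1$-a.e.\ there.

Call an arc $L_i$ \emph{long} if
\[
q_i\int_{L_i}\vartheta^{\alpha-1}d\Ch^1>C_0q_i^\alpha,\qquad C_0:=\frac2\alpha\operatorname{diam}Q_1,
\]
and \emph{short} otherwise. Split $\vartheta=\vartheta_{\rm l}+\vartheta_{\rm s}$ accordingly, and let $\Gamma':=\{\vartheta_{\rm s}>\vartheta/2\}$. Since $q_i\le\vartheta$ on $L_i$,
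\[
\Ch^1(\Gamma')\le2\sum_{\rm short}\int_{L_i}\frac{q_i}\vartheta\le2\sum_{\rm short}\int_{L_i}\Big(\frac{q_i}\vartheta\Big)^{1-\alpha}\le2C_0N .
\]
Replace each long arc by a segment. These segments cost at most $\frac\alpha2\int\vartheta^{\alpha-1}\vartheta_{\rm l}$. By concavity, $\vartheta_{\rm s}^\alpha\le\vartheta^\alpha-\alpha\vartheta^{\alpha-1}\vartheta_{\rm l}$. Lemma~\ref{Le:W}(ii) therefore gives
\[
W(\mu')\le\int\Big(\vartheta^\alpha-\frac\alpha2\vartheta^{\alpha-1}\vartheta_{\rm l}\Big)d\Ch^1\le\int_{\Gamma\cap Q}\vartheta^\alpha\Big(1-\frac\alpha4\chi_{\Gamma\setminus\Gamma'}\Big)d\Ch^1 .
\]
Let $P(z)$ be the probability that $z\notin\Gamma'$. By H\"older's inequality, the expectation of the last integrand at $z$ is at most
\[
\theta^\alpha\Big(1-\frac\alpha4P\Big)^{1-\alpha}\le\theta^\alpha\Big(1-\frac{\alpha(1-\alpha)}4P\Big).
\]
Some realisation satisfies $\int_{(\Gamma\cap Q)\setminus\Gamma'}\theta^\alpha\le\int_{\Gamma\cap Q}\theta^\alpha P$. This proves \eqref{eq:round}.

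Letting $\varsigma\to0$ gives $W(\mu_t)\le\int_{\Gamma\cap Q}\theta^\alpha$. We compare \eqref{eq:UB} with \eqref{eq:LB} and with $\nu_\infty\ge m+|Y|^2dx$. It follows that $Y=\widetilde Y$, that $m=c_*\theta^\alpha\Ch^1\lfloor\Gamma$, and that $\nu_\infty=|Y|^2dx+m$. Going back to \eqref{eq:UB} and \eqref{eq:round}, we also obtain
\begin{equation}\label{eq:two}
m(Q)\le c_*W(\mu_t),\qquad m(Q\setminus\Gamma')\le C\varsigma^\alpha .
\end{equation}

\paragraph{Iteration}
For $p\ge0$, consider the following statement: for every $t_1<1$ there is $C'$ such that, for every integer $N\ge1$, some Borel set $\Gamma_N$ satisfies
\begin{equation}\label{eq:Pp}
\Ch^1(\Gamma_N)\le C'N,\qquad m(Q_{t_1}\setminus\Gamma_N)\le C'N^{-p}.
\end{equation}
It holds for $p=0$. We show that if it holds for $p$, then it holds for $p+1-\alpha$. The constant $C'$ may change from line to line.

Take $\Gamma_N$ for a cube $Q_{t_2}$ with $t_1<t_2<1$. By the coarea inequality there is $t\in(t_1,t_2)$, satisfying \eqref{eq:UB}, such that $\partial Q_t$ meets $\Gamma_N$ in at most $C'N$ points, and such that the other atoms of $\mu_t$ satisfy $\sum\theta^\alpha\le C'N^{-p}$. Let $X$ consist of the atoms on $\Gamma_N$ and the $N$ largest of the others. Each remaining atom has $\theta^\alpha\le C'N^{-p-1}$. Hence
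\[
\varsigma^\alpha\le\Big(\max\theta^{1-\alpha}\sum\theta^\alpha\Big)^\alpha\le C'N^{-(p+1)(1-\alpha)-p\alpha}=C'N^{-(p+1-\alpha)},
\]
where the maximum and the sum are over the remaining atoms. By \eqref{eq:two}, the set $\Gamma'$ has the required properties. So \eqref{eq:Pp} holds for every $p$.

\paragraph{Proof of \eqref{eq:conc}}
Apply \eqref{eq:Pp} with $t_1=\frac12$, $p=8(d+6)$ and $N=\lceil\delta^{-1/8}\rceil$. At most $C'N/\delta$ points $x\in\mathcal X_\delta$ satisfy $\Ch^1(\Gamma_N\cap Q_{2\delta}(x))>\delta/2$. For any other $x$ there is $t\in(\delta,2\delta)$, satisfying \eqref{eq:UB}, such that $\partial Q_t(x)$ misses $\Gamma_N$ and the atoms of $\mu_t$ satisfy $\sum\theta^\alpha\le C'N^{-p}/\delta$. By \eqref{eq:two} and Lemma~\ref{Le:W}(i),
\[
m(\overline Q_\delta(x))\le c_*W(\mu_t)\le C\delta\sum\theta^\alpha\le C'\delta^{d+6}.
\]
This completes the proof of Proposition~\ref{Pr:Lim}. \qed

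\section{Proofs of the main theorems}\label{Se:End}

\subsection{Three consequences of Proposition \ref{Pr:Lim}}

\begin{lemma}\label{Le:Clear}
There is $c_0=c_0(d)\in(0,1)$ such that a thin local minimiser in $Q_1$ with $\eps,e,F\le c_0$ satisfies $|\Om\cap Q_{1/2}|=0$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,\frac12)$ such that $\delta^{1-d}\int_{Q_\delta}|Y|^2\le\frac14\int_{Q_1}|Y|^2$ for all harmonic $Y$. Arguing by contradiction with case (a), we find $c>0$ such that $e(0,\delta)\le e/2$ whenever $\eps\le c$, $e\le c$ and $F^2\le ce$. If instead $F^2>ce$, then trivially $e(0,\delta)\le\delta^{1-d}F^2/c$. So for thin local minimisers with $\eps,e\le c$,
\[
e(0,\delta)\le\tfrac12e+CF^2 .
\]
Start from $Q_{1/2}(x)$ with $x\in Q_{1/2}$. The source decays geometrically with the scale. If $c_0$ is small, the inequality can thus be iterated, and \eqref{eq:vol} keeps the cubes thin. Hence $e(x,r)\to0$ as $r\to0$, and $x$ is not in the reduced boundary of $\Om$. So $\chi_\Om$ is constant in $Q_{1/2}$, and it vanishes by \eqref{eq:vol}.
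\end{proof}

We give each cube the weight
\[
\Phi(x,r):=r^{d-3/2}e(x,r)^{3/10}.
\]
The next lemma fixes the constant $\eta$ in the definition of good cubes.

\begin{lemma}\label{Le:Dec}
There is $\eta=\eta(d)\in(0,c_0]$ with the following property. Let $(\Om,j)$ be a thin local minimiser in $Q_1$ with $\eps\le\eta$, $\eps^{d-2}e\le\eta$, $F\le\eta$ and $e>c_0$. If $Q_1$ is not good, then there is a dyadic number $\delta\in[\eta,\frac18]$ such that
\begin{equation}\label{eq:dec}
\sum_{x\in\mathcal X_\delta,\ e(x,\delta)>c_0}\Phi(x,\delta)\le\tfrac12\Phi(0,1).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples for $\eta=1/k$. A subsequence falls under case (c) if the energies are unbounded. If they are bounded, then $\Lambda_k<1/k$ for large $k$, and a subsequence falls under case (b). Fix a small dyadic $\delta$. We estimate the upper limit, as $k\to\infty$, of the sum in \eqref{eq:dec} divided by $e_k^{3/10}$.

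The cubes $Q_\delta(x)$, $x\in\mathcal X_\delta$, have bounded overlap. By H\"older's inequality, the exceptional points in \eqref{eq:conc} contribute at most
\[
C'\delta^{\,d-\frac32-\frac3{10}(d-1)}\big(\delta^{-9/8}\big)^{7/10}\le C'\delta^{1/10},
\]
because $d\ge3$. In case (b), the other points satisfy $\limsup_ke_k(x,\delta)\le C'e_\infty\delta<c_0$, so they do not appear in the sum for large $k$. In case (c) we have $Y=0$, and they contribute at most
\[
C'\delta^{-d}\delta^{d-3/2}(\delta^7)^{3/10}=C'\delta^{3/5}.
\]
So \eqref{eq:dec} holds for some fixed $\delta$ and all large $k$, a contradiction.
\end{proof}

\begin{lemma}\label{Le:Desc}
There is $\eta_1=\eta_1(d)>0$ such that, if a thin local minimiser in $Q_1$ satisfies $\eps^{d-2}e\le\eta_1$ and $1+\Theta(F)\le\eta_1e$, then $e(x,\delta)\le\delta^6e$ for some $\delta\in[\eta_1,\frac18]$ and some $x\in\mathcal X_\delta$.
\end{lemma}

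\begin{proof}
Counterexamples for $\eta_1=1/k$ fall under case (c). For small $\delta$, the set $\mathcal X_\delta$ has more than $C'\delta^{-9/8}$ points. By \eqref{eq:conc}, one of them satisfies $\limsup_ke_k(x,\delta)/e_k\le C'\delta^7<\delta^6$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Th:Rep}}

We choose a small dyadic number $\delta_1$, depending on $d$, $s$ and $M$, then a large integer $n$, and finally $\eps_1$. Put $\rho_0:=\delta_1\eta^n$. Every cube used below lies in $Q_1$ and has a dyadic radius in $[\rho_0,\delta_1]$. Its source is at most $M\delta_1^{3/2}\le\eta$, and its energy is at most $M\rho_0^{1-d}$. For small $\eps_1$, all these cubes are thin by \eqref{eq:vol}, and the smallness conditions on $\eps$ in Lemmas~\ref{Le:Nuc}, \ref{Le:Clear} and~\ref{Le:Dec} hold in them. We shall use the identity
\begin{equation}\label{eq:leak}
\int_\Om j\cdot\nabla\psi=-\int_{\Om^c}j\cdot\nabla\psi-\int\psi\Div j,\qquad\psi\in C_c^\infty(Q_1).
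\end{equation}

\underline{A test function.}
Take $\psi_0\in C_c^\infty(Q_1)$ with $|\nabla^2\psi_0|\le1$ and $|\int_\Om j\cdot\nabla\psi_0|\ge1/(2M)$. In $Q_1\setminus Q_{1-5\delta_1}$ we have $|\psi_0|\le C\delta_1^2$ and $|\nabla\psi_0|\le C\delta_1$. Cut $\psi_0$ off in this layer. By \eqref{eq:leak}, this changes the integral by at most $CM\delta_1$. We obtain $\psi\in C_c^\infty(Q_{1-4\delta_1})$ with
\begin{equation}\label{eq:psi}
\|\psi\|_{C^2}\le C,\qquad\Big|\int_\Om j\cdot\nabla\psi\Big|\ge\frac1{4M}.
\end{equation}

\underline{A stopping time.}
Start with the cubes $Q_{\delta_1}(x)$ such that $x\in\frac{\delta_1}4\mathbf Z^d\cap Q_{1-3\delta_1}$ and $e(x,\delta_1)>c_0$. Keep the good ones. Replace each of the others by the subcubes that appear in the rescaled version of \eqref{eq:dec}. Perform this operation $n$ times.

By Lemma~\ref{Le:Clear}, at every stage the quarter cubes $Q_{r/4}(x)$ of the family cover almost all of $\Om\cap Q_{1-4\delta_1}$. The doubles of all the cubes lie in $Q_1$. The total weight of the cubes that are not good is at least halved at each stage. We choose $n=n(d,M,\delta_1)$ so that it is finally at most $\delta_1$.

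For each radius $r$, select among the final cubes of that radius a maximal subfamily whose centres are $r/8$ apart in the maximum norm. List all the selected cubes as $Q_{r_i}(x_i)$, with nonincreasing radii. The cubes $Q_{3r_i/8}(x_i)$ still cover almost all of $\Om\cap Q_{1-4\delta_1}$.

\underline{Counting.}
Take $\zeta_i\in C_c^\infty(Q_{r_i/2}(x_i);[0,1])$ equal to $1$ on $Q_{3r_i/8}(x_i)$, with $|\nabla^l\zeta_i|\le Cr_i^{-l}$ for $l\le2$. Put
\[
\psi_i:=\psi\,\zeta_i\prod_{i'<i}(1-\zeta_{i'}).
\]
Selected cubes of equal radius have bounded overlap, and only dyadic radii $r_{i'}\ge r_i$ enter $\psi_i$. Hence $|\nabla^l\psi_i|\le Cr_i^{-l}$ for $l\le2$. The function $\psi-\sum\psi_i$ vanishes on an open set that contains almost all of $\Om$. By \eqref{eq:psi}, \eqref{eq:leak}, Lemma~\ref{Le:Nuc} and the inequality $e(x_i,r_i)>c_0$,
\[
\frac1{4M}\le\sum_i\Big|\int_\Om j\cdot\nabla\psi_i\Big|\le C\sum_i\Phi(x_i,r_i)\le C\delta_1+C\sum_{\rho\le\delta_1\text{ dyadic}}N_\rho\,\rho^{d-3/2}.
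\]
Here $N_\rho$ is the number of selected good cubes of radius $\rho$, and $C$ depends only on $d$.

If $N_\rho\le100^d\rho^{-s}$ for every $\rho$, the right-hand side is at most $C\delta_1+C(d,s)\delta_1^{d-3/2-s}$. This is impossible for small $\delta_1$. So $N_\rho>100^d\rho^{-s}$ for some $\rho\in[\rho_0,\delta_1]$. The centres of these cubes are $\rho/8$ apart, so we can choose at least $\rho^{-s}$ of them that are $4\rho$ apart. \qed

\subsection{Proof of Theorem \ref{Th:Main}}

Let $\Om$ be an optimal design, let $\eps$ and $\lambda$ be given by \eqref{eq:param}, and let $j=\lambda\beta_\Om\nabla u_\Om$. Constants may now depend on $\Dsf$, $Q$ and $f$. In the range \eqref{eq:range} we have $\gamma_0^{-1/2}\le\lambda\le\beta$ and $\eps^{d-2}\lambda^\alpha=(\beta\gamma)^{-\alpha/2}$. Since $\alpha\ge\frac23$,
\begin{equation}\label{eq:small}
\eps^{d-2}\Theta(\lambda)\le C(\log\beta)^{-1/3},
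\end{equation}
which is as small as we wish for large $\beta_0$.

\underline{The total energy.}
Extend $-\lambda f$ to a function of mean zero, bounded by $C\lambda$, on a large cube containing $\Dsf$. Apply Lemma~\ref{Le:Irr} to it, and use the pair $(A\cap\Dsf,J+G)$ in \eqref{eq:dual}. The trace and isoperimetric inequalities give $\Per(A\cap\Dsf)\le C\Per(A)$. Hence
\[
\nu_{\Om,j}(\overline\Dsf)\le C\Theta(\lambda).
\]
By \eqref{eq:small} the perimeter of $\Om$ is small. So is its volume, and $\Om$ is thin in $Q$.

\underline{A first leaking cube.}
The source of a cube of radius $r$ is at most $\phi(r):=\lambda\|f\|_{L^\infty}r^{3/2}$. For $0<\delta<1$ and $K\ge0$ we have
\begin{equation}\label{eq:Theta}
\Theta(\delta^{3/2}K)\ge\delta^6\Theta(K),
\end{equation}
because $\log(2+K)\le\big(1+\frac{3\log(1/\delta)}{2\log2}\big)\log(2+\delta^{3/2}K)\le\delta^{-9/4}\log(2+\delta^{3/2}K)$.

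Fix $C_1\ge2^{d+6}/\eta_1$, independent of $\beta$ and $\gamma$, such that the cube $Q$ satisfies
\begin{equation}\label{eq:inv}
e(x,r)\le C_1\Theta(\phi(r)).
\end{equation}
Let $\phi_0\ge1$ be a large constant. As long as the current cube has $\phi(r)>\phi_0$, we pass to a subcube by the following rule.
\begin{itemize}
\item If $e(x,r)\ge2\Theta(\phi(r))/\eta_1$, we take the subcube given by Lemma~\ref{Le:Desc}. The lemma applies by \eqref{eq:small} and \eqref{eq:inv}.
\item Otherwise we take $Q_{r/2}(x)$, whose energy is at most $2^{d-1}e(x,r)$.
\end{itemize}
By \eqref{eq:Theta}, both choices preserve \eqref{eq:inv}. By \eqref{eq:vol} and \eqref{eq:small}, both preserve thinness.

Choose $\gamma_0$ so small that $\phi>\phi_0$ for the cube $Q$. The process then stops at a thin cube $Q_r(x)\subset Q$ with
\[
\eta_1^{3/2}\phi_0\le\phi(r)\le\phi_0,\qquad e(x,r)\le C_1\Theta(\phi_0).
\]
Test the rescaled identity \eqref{eq:leak} with a fixed nonnegative function. Since $f$ is bounded below on $Q$,
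\[
\Lambda(x,r)\ge c\phi_0-C\big(C_1\Theta(\phi_0)\big)^{1/2}\ge1
\]
if $\phi_0$ is large. The choices of $\phi_0$ and $\gamma_0$ do not involve $s$. Theorem~\ref{Th:Rep} applies in this cube, with $M$ depending only on $\Dsf$, $Q$ and $f$. For large $\beta_0$ it provides a good cube $Q^0\subset Q$, of radius $r_0$ say.

\underline{The Cantor set.}
Let $\rho_0$ and $\eps_1$ be given by Theorem~\ref{Th:Rep} for $M=1/\eta$, and take $\beta_0$ so large that $\eps\le\eps_1$. Apply the theorem to $Q^0$, then to each of the good cubes obtained, and so on. Let $\Sigma$ be the intersection, over all generations, of the unions of the closed cubes.

Give $Q^0$ unit mass, and divide the mass of each cube equally among its children. This defines a probability measure on $\Sigma$, for which a cube of the construction of radius $r$ has mass at most $(r/r_0)^s$. For $t<r_0$, the maximal cubes of the construction with radius at most $t$ are disjoint and have radius at least $\rho_0t$. A ball of radius $t$ meets at most $C\rho_0^{-d}$ of them, so it has mass at most $C\rho_0^{-d}(t/r_0)^s$. The mass distribution principle gives $\Ch^s(\Sigma)>0$.

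A good cube is thin and has positive leak. It therefore contains both phases and meets $\partial\Om$. Hence $\Sigma\subset\partial\Om$. Let $y\in\Sigma$, and let $Q_r(x)$ be a cube of the construction containing $y$. It contains the double of the child in which $y$ lies, and hence $Q_{\rho_0r}(y)$. By \eqref{eq:vol},
\[
\frac{|\Om\cap Q_{\rho_0r}(y)|}{|Q_{\rho_0r}|}\le C\rho_0^{-d}(\eps^{d-2}/\eta)^{d/(d-1)}\le\frac14
\]
for large $\beta_0$. Since $r$ can be taken arbitrarily small, and $\Om$ has density $\frac12$ at regular points, (ii) follows.

\underline{Integrability of the gradient.}
In late generations the source tends to zero, while the leak is at least $\eta$. By \eqref{eq:leak}, $\int_{Q_r(x)\setminus\Om}|j|\ge cr^{d-1/2}$ for these cubes. With $q=2(d-s)$, H\"older's inequality gives
\[
\int_{Q_r(x)\setminus\Om}|j|^q\ge cr^{d-q/2}=cr^s .
\]
In each generation $\sum r^s\ge r_0^s$, whereas the total volume of the cubes tends to zero. Hence $j\chi_{\Om^c}\notin L^q(Q)$. Since $j=\lambda\nabla u_\Om$ outside $\Om$, the proof is complete. \qed

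\section*{Appendix}

\paragraph{Proof of Lemma \ref{Le:W}(i)}
Let $\mu$ be balanced and finitely supported in a subset of $\partial Q_t(x)$ of diameter at most $\rho$. Its support meets at most $C2^{i(d-1)}$ cubes of a dyadic grid of side $2^{-i}\rho$. Move the mass from the centre of each such cube to the centre of its parent. By H\"older's inequality and \eqref{eq:alpha}, generation $i$ costs at most $C\rho2^{-i\alpha/2}\|\mu\|^\alpha$. Joining the atoms to the centres of a sufficiently fine generation costs as little as we wish. Hence
\[
W(\mu)\le C\rho\|\mu\|^\alpha .
\]

Next let $\mu_l\rightharpoonup0$ be balanced and finitely supported on $\partial Q_t(x)$. Along a subsequence, $|\mu_l|$ converges. Partition $\partial Q_t(x)$ into $O(\rho^{1-d})$ sets of diameter at most $\rho$ whose relative boundaries are null for the limit. By the previous bound, gathering the mass of each set at one of its points costs $O(\rho^{\alpha/2})$ in total, uniformly in $l$. The gathered masses tend to zero. Hence $W(\mu_l)\to0$.

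Since $|W(\mu)-W(\mu')|\le W(\mu-\mu')$, the function $W$ has a limit along every weakly-$*$ convergent sequence of finitely supported balanced measures, and this limit depends only on the limit measure. This defines the extension. Every balanced $\mu$ is the limit of such a sequence with total variations at most $\|\mu\|$, and the stated properties follow. \qed

\paragraph{Proof of Lemma \ref{Le:W}(ii)}
Parametrise the arcs by arc length, and put $L=\bigcup L_i$ and $\vartheta=\sum q_i\chi_{L_i}$. For $z\in L$, let $L_z$ be the intersection of the arcs through $z$. The other arcs miss a neighbourhood of $z$. For $\Ch^1$-a.e.\ $z$, the point $z$ is not an endpoint, each arc through $z$ is differentiable there with unit speed, and both $L$ and $L_z$ have density one at $z$.

Fix $\delta\in(0,1)$. For such $z$ and all small $r$, we have $\Ch^1(L\cap B_r(z))\le(2+\delta)r$ and $\Ch^1(L_z\cap B_r(z))\ge(2-\delta)r$. Moreover, there are $z_\pm\in L_z$ with $|z_+-z_-|\ge(2-\delta)r$ such that each arc through $z$ stays in $B_r(z)$ between $z_-$ and $z_+$. By the Vitali--Besicovitch theorem, finitely many disjoint balls of this kind cover $L$ up to a set of length $\delta$.

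In each ball, replace the subarcs between $z_-$ and $z_+$ by the segment $[z_-,z_+]$. It carries a flux of at most $\vartheta(z)$, so it costs at most $\frac2{2-\delta}\int_{B_r(z)}\vartheta^\alpha d\Ch^1$. The remaining subarcs have total length $O(\delta)$, and we replace them by their chords. Letting $\delta\to0$ gives the claim. \qed

\begin{thebibliography}{99}\small

\bibitem{AB} L.~Ambrosio and G.~Buttazzo. An optimal design problem with perimeter penalization. \emph{Calc. Var. Partial Differential Equations}, 1:55--69, 1993.

\bibitem{AR} A.~Arroyo-Rabasa. Regularity for free interface variational problems in a general class of gradients. \emph{Calc. Var. Partial Differential Equations}, 55, 2016.

\bibitem{BMS} P.~Baumann, I.~Mazari-Fouquer, and K.~Sturm. The topological state derivative: an optimal control perspective on topology optimisation. arXiv:2211.09909, 2022.

\bibitem{Be} A.~Bejan. Constructal-theory network of conducting paths for cooling a heat generating volume. \emph{Int. J. Heat Mass Transfer}, 40:799--816, 1997.

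\bibitem{BCM} M.~Bernot, V.~Caselles, and J.-M.~Morel. \emph{Optimal transportation networks}, volume 1955 of \emph{Lecture Notes in Mathematics}. Springer, 2009.

\bibitem{Ca} L.~Carleson. Removable singularities of continuous harmonic functions in $R^m$. \emph{Math. Scand.}, 12:15--18, 1963.

\bibitem{CDMS} M.~Colombo, A.~De Rosa, A.~Marchese, and S.~Stuvard. On the lower semicontinuous envelope of functionals defined on polyhedral chains. \emph{Nonlinear Anal.}, 163:201--215, 2017.

\bibitem{CGOS} S.~Conti, M.~Goldman, F.~Otto, and S.~Serfaty. A branched transport limit of the Ginzburg--Landau functional. \emph{J. \'Ec. polytech. Math.}, 5:317--375, 2018.

\bibitem{DCL} E.~De Giorgi, M.~Carriero, and A.~Leaci. Existence theorem for a minimum problem with free discontinuity set. \emph{Arch. Rational Mech. Anal.}, 108:195--218, 1989.

\bibitem{De} M.~C.~Delfour. Topological derivative of state-constrained objective functions: a direct method. \emph{SIAM J. Control Optim.}, 60:22--47, 2022.

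\bibitem{DF} G.~De Philippis and A.~Figalli. A note on the dimension of the singular set in free interface problems. \emph{Differential Integral Equations}, 28, 2015. arXiv:1405.7827.

\bibitem{DGR} G.~De Philippis, M.~Goldman, and B.~Ruffini. From energy bounds to dimensional estimates in a branched transport model for type-I superconductors. arXiv:2304.12715, 2023.

\bibitem{DHV} G.~De Philippis, J.~Hirsch, and G.~Vescovo. Regularity of minimizers for a model of charged droplets. arXiv:1901.02546, 2019.

\bibitem{EF} L.~Esposito and N.~Fusco. A remark on a free interface problem with volume constraint. \emph{J. Convex Anal.}, 18:417--426, 2011.

\bibitem{FJ} N.~Fusco and V.~Julin. On the regularity of critical and minimal sets of a free interface problem. \emph{Interfaces Free Bound.}, 17, 2015. arXiv:1309.6810.

\bibitem{HP} R.~Harvey and J.~Polking. Removable singularities of solutions of linear partial differential equations. \emph{Acta Math.}, 125:39--56, 1970.

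\bibitem{Lin} F.-H.~Lin. Variational problems with free interfaces. \emph{Calc. Var. Partial Differential Equations}, 1:149--168, 1993.

\bibitem{LK} F.-H.~Lin and R.~V.~Kohn. Partial regularity for optimal design problems involving both bulk and surface energies. \emph{Chinese Ann. Math. Ser. B}, 20:137--158, 1999.

\bibitem{OS} \'E.~Oudet and F.~Santambrogio. A Modica--Mortola approximation for branched transport and applications. \emph{Arch. Ration. Mech. Anal.}, 201:115--142, 2011.

\bibitem{PS} E.~Paolini and E.~Stepanov. Decomposition of acyclic normal currents in a metric space. \emph{J. Funct. Anal.}, 263:3358--3390, 2012.

\bibitem{PSX} P.~Pegon, F.~Santambrogio, and Q.~Xia. A fractal shape optimization problem in branched transport. arXiv:1709.01415, 2017.

\bibitem{Sm} S.~K.~Smirnov. Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows. \emph{St. Petersburg Math. J.}, 5:841--867, 1994.

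\bibitem{SZ} J.~Soko{\l}owski and A.~\.Zochowski. On the topological derivative in shape optimization. \emph{SIAM J. Control Optim.}, 37:1251--1272, 1999.

\bibitem{SLB} H.~A.~Stone, J.~R.~Lister, and M.~P.~Brenner. Drops with conical ends in electric and magnetic fields. \emph{Proc. R. Soc. Lond. A}, 455:329--347, 1999.

\bibitem{Wh} B.~White. Rectifiability of flat chains. \emph{Ann. of Math.}, 150:165--184, 1999.

\bibitem{Xia1} Q.~Xia. Optimal paths related to transport problems. \emph{Commun. Contemp. Math.}, 5:251--279, 2003.

\bibitem{Xia2} Q.~Xia. Interior regularity of optimal transport paths. \emph{Calc. Var. Partial Differential Equations}, 20:283--299, 2004.

\end{thebibliography}
\end{document}
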